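\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\sub}[1]{\par\vspace{8pt}\noindent\textbf{#1}\hspace*{0.5em}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\bra}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\title{Neumann and Dirichlet problems on arbitrary domains.\\ Growth of the spectral flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Friedlander's inequality $\mu_{k+1}\le\lambda_k$ compares the Neumann and Dirichlet
eigenvalues of a domain in $\R^d$. We show that, for every $d\ge2$, the shift $1$ can be
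replaced by a positive power of $k$, with a constant independent of the domain.
Our first result gives the shift $ck^\alpha$ for every $\alpha<1-2/d$ if $d\ge3$, and for
every $\alpha<1/8$ if $d=2$. In particular, the inequality $\mu_{k+d}\le\lambda_k$
conjectured by Levine and Weinberger holds for all domains once $k$ exceeds a number
depending only on $d$. Our second result reaches every exponent below the critical
value $1-1/d$, with a constant inversely proportional to the isoperimetric ratio.
\end{abstract}

\tableofcontents

\section*{Preface}
\addcontentsline{toc}{section}{Preface}

Let $\lambda_1\le\lambda_2\le\dots$ be the Dirichlet eigenvalues and
$0=\mu_1\le\mu_2\le\dots$ the Neumann eigenvalues of the Laplacian on a bounded domain
$\Om\subset\R^d$, $d\ge2$. The variational principle gives $\mu_k\le\lambda_k$.
A classical problem asks how far the index on the left can be raised.

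\sub{Constant shifts.}
Payne obtained the shift $2$ for smooth convex planar domains \cite{Pa}.
Levine and Weinberger proved $\mu_{k+d}\le\lambda_k$ for convex domains in $\R^d$ \cite{LW};
the conjecture that convexity is unnecessary bears their names.
For general domains the shift $1$ is due to Friedlander \cite{Fr}, and Filonov gave a short
proof of the strict inequality \cite{Fi}. Rohleder obtained the shift $2$ for simply
connected planar domains \cite{Ro}.

\sub{Growing shifts.}
Levine and Weinberger also asked whether the shift can grow with $k$.
Safarov and Filonov bounded the difference of the two counting functions from below by
$C(\Om)\lambda^{(d-3)/2}$ \cite{SF}. Freitas and Gama obtained a shift of order
$k^{1-3/d}$ on Lipschitz domains for $d\ge4$, and a shift of order $k^{1-1/d}$ for large $k$
on a class of domains with two-term Weyl asymptotics \cite{FG}. They proposed
$k^{1-1/d}$ as the correct order of a shift independent of the domain.

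In these results either the constant or the first admissible index depends on $\Om$.
To our knowledge, no shift tending to infinity with $k$ and valid for all domains was known
in any dimension. P\'olya's conjecture, whose Dirichlet part was recently proved for simply
connected planar domains by Tang and Wang \cite{TW}, would not by itself give one:
it places the Weyl term between the counting functions but does not say how far apart they are.

\sub{Spectral flow.}
The local boundary conditions $\p_\nu u+tu=0$, $0\le t\le\infty$, join the Neumann problem
to the Dirichlet problem. The difference of the counting functions at $\lambda$ is the
spectral flow of this path through $\lambda$.

Our strategy has a parallel in Prokhorova's work on self-adjoint local boundary problems
\cite{P1,P2}. There the spectral flow and the family index are read off from the negative
subspace of a Hermitian form on the boundary data, while definite forms lead to invertible
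problems and can be added freely. Here we estimate the negative subspace of the boundary
form of the Helmholtz equation, whose role in this problem was discovered by Friedlander.
In the plane we add a definite form on the complement of the domain, and use the resulting
invertible problem to cut one negative direction into many.
Our operators have second order and our parameter space is an interval, so the theorems of
\cite{P1,P2} are not applied and no $K$-theory is needed.

\sub{Universal growth.}
This paper answers the question of Levine and Weinberger for all domains at once, in every
dimension $d\ge2$. We do not reach the conjectured exponent $1-1/d$ in this generality.
We come arbitrarily close to it when the isoperimetric ratio is bounded.

\section{Introduction}

\sub{Conventions.}
A ``domain'' is a non-empty bounded open subset of $\R^d$, $d\ge2$, with Lipschitz boundary.
It need not be connected, and no constant depends on its Lipschitz character.
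We fix a small $\eps>0$. The notation $a\lesssim b$ means that $a$ is at most a constant
multiple of $b$, with a constant depending only on $d$ and $\eps$.
The letter $C$ denotes constants depending only on $d$.
Unmarked norms of functions are $L^2$-norms, and $\norm{\cdot}_1$, $\norm{\cdot}_2$ are the
trace and Hilbert--Schmidt norms of operators. We write $S=S^{d-1}$, $P=-\Delta-1$, and
$\hat f(p)=\int e^{-ip\cdot x}f(x)\,dx$.

\sub{Universal shift.} Our main result is the following.

\medskip\noindent\textbf{Theorem \ref{thm:main}.}
\textit{Let $0<\alpha<1/8$ if $d=2$, and $0<\alpha<1-2/d$ if $d\ge3$. There is
$c=c(d,\alpha)>0$ such that
\[ \mu_{k+\lfloor ck^\alpha\rfloor}\le\lambda_k \]
for every domain in $\R^d$ and every $k\ge1$.}

\medskip
Consequently there is $k_0(d)$ such that $\mu_{k+d}\le\lambda_k$ for every domain in $\R^d$
and every $k\ge k_0(d)$. We do not settle the Levine--Weinberger conjecture for the
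remaining indices.

\sub{Isoperimetric ratio.}
Let $I(\Om)=|\p\Om|/|\Om|^{1-1/d}$.

\medskip\noindent\textbf{Theorem \ref{thm:iso}.}
\textit{Let $0<\alpha<1-1/d$. There is $c=c(d,\alpha)>0$ such that
\[ \mu_{k+\lfloor ck^\alpha/I(\Om)\rfloor}\le\lambda_k \]
for every domain $\Om\subset\R^d$ and every $k\ge1$.}

\medskip
On a cube the difference of the counting functions at $\lambda_k$ has order $k^{1-1/d}$,
by a count of lattice points. So no exponent above $1-1/d$ is possible in either theorem.

\sub{The proofs.}
On superpositions of plane waves the boundary form is an integral operator $A$ on the sphere
with trace zero. Hence half of its trace norm comes from negative eigenvalues.
This operator and its Hilbert--Schmidt norm were already used in \cite{SF}.

The first new step is an isoperimetric inequality for the trace norm
(Sections \ref{sec:cubes}--\ref{sec:trace}). We select about $k^{1-1/d}$ places where $\Om$
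borders on an almost empty ball. Such a place either yields a localized negative direction
or reflects waves from many directions. Its position is chosen so that these waves are almost
orthogonal to the waves reflected at the other places. Together with the Hilbert--Schmidt
bound, this proves Theorem \ref{thm:iso} and the case $d\ge3$ of Theorem \ref{thm:main}.

In the plane the Hilbert--Schmidt bound allows a few very large negative eigenvalues to carry
the whole trace. The second new step (Section \ref{sec:split}) shows that each of them
splits into many negative directions, represented by solutions with sources outside $\Om$.

\section{The boundary form}

\sub{Normalization.}
We rescale $\Om$ so that $\lambda_k=1$. We may increase $k$ until it equals the number of
Dirichlet eigenvalues not exceeding $1$. Let $k+g$ be the corresponding number of Neumann
eigenvalues. Then $g\ge0$ and $\mu_{k+g}\le\lambda_k$, and our task is to bound $g$ from
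below. Decreasing $c$, we may assume that $k$ is large in terms of $d$ and $\eps$.
Since $I(\Om)\gtrsim1$, we may also assume that $g\le k$.

\sub{Negative subspaces.}
For an open set $U$ put
\[ q_U(u,v)=\int_U(\nabla u\cdot\nabla\bar v-u\bar v),\qquad q_U(u)=q_U(u,u),\qquad q=q_\Om. \]
On solutions of $Pu=0$ in $\Om$, Green's formula identifies $q(u)$ with the boundary form
$\bra{\p_\nu u,u}_{\p\Om}$. Let $m$ be the maximal dimension of a space of such solutions in
$H^1(\Om)$ on which $q$ is negative definite.

\begin{prop}[cf.\ \cite{Fr,Fi}]\label{prop:gm} We have $g\ge m$. \end{prop}

\begin{proof}
Let $V$ be the span of the first $k$ Dirichlet eigenfunctions, and let $W$ be a negative
space of solutions. Solutions are $q$-orthogonal to $H^1_0(\Om)$. Therefore $V\cap W=0$ and
$q\le0$ on $V\oplus W$. The min-max principle completes the proof.
\end{proof}

Very accurate approximate solutions can be used in place of exact ones.

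\begin{prop}\label{prop:corr}
Let $a\mapsto w_a\in H^1(\Om)$ be a linear map on a normed space of dimension $N$. Suppose that
\[ \norm{w_a}_{H^1}\lesssim|a|,\qquad q(w_a)\le-\delta|a|^2,\qquad
 |q(w_a,\varphi)|\le\delta'|a|\,\norm{\varphi}_{H^1}\quad(\varphi\in H^1_0(\Om)), \]
where $0<\delta\le1$ and $(1+|\Om|)\delta'/\delta$ is sufficiently small. Then $m\ge N$.
\end{prop}

\begin{proof}
Write $q(w_a,\cdot)=\bra{v,\cdot}_{H^1}$ with $v\in H^1_0(\Om)$, so that
$\norm v_{H^1}\le\delta'|a|$. Extend $v$ by zero. Let $G$ be the outgoing fundamental solution
of $P$, and put $z=G*(1-\Delta)v$.

Split $G$ by a smooth compactly supported Fourier cutoff equal to $1$ on $\{|\xi|\le2\}$.
The high frequency part maps $H^{-1}$ to $H^1$. The low frequency part is a function bounded
together with all its derivatives. Hence
$\norm z_{H^1(\Om)}\lesssim(1+|\Om|)\delta'|a|$. Thus $w_a-z$ is a solution in $\Om$, depends
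linearly on $a$, and satisfies $q(w_a-z)<0$ for $a\ne0$.
\end{proof}

\sub{Plane waves.}
For $f\in L^2(S)$ put $u_f(x)=\int_Se^{ix\cdot\xi}f(\xi)\,d\xi$. For a bounded open set $U$
with indicator function $\chi$ we have $q_U(u_f)=\bra{Af,f}$, where $A=A^U$ has the smooth kernel
\[ A(\eta,\xi)=-\tfrac12|\eta-\xi|^2\,\hat\chi(\eta-\xi). \]
A \textit{cap} is the intersection of $S$ with a ball of radius $1/2$ centered on $S$.
Let $A_\Sigma$ be the compression of $A$ to $L^2(\Sigma)$ for a cap $\Sigma$.
Its kernel vanishes on the diagonal, so
\begin{equation}\label{eq:tr0} \Tr A_\Sigma=0. \end{equation}
We use the coordinates $p=\eta-\xi$ and $n=(\xi+\eta)/|\xi+\eta|\in S\cap p^\perp$. In them
\begin{equation}\label{eq:jac}
 d\xi\,d\eta=J(p)\,dn\,dp,\qquad J(p)=|p|^{-1}(1-|p|^2/4)^{(d-3)/2},
\end{equation}
where $dn$ is the counting measure if $d=2$.

\begin{prop}\label{prop:HS}
For every cap, $\norm{A^\Om_\Sigma}_1^2\lesssim m\cdot\min(|\Om|,|\p\Om|)$.
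\end{prop}

\begin{proof}
The operator has at most $m$ negative eigenvalues. By \eqref{eq:tr0},
$\norm{A_\Sigma}_1\le2\sqrt m\,\norm{A_\Sigma}_2$. By \eqref{eq:jac} and Plancherel's theorem,
\[ \norm{A_\Sigma}_2^2\lesssim\int_{|p|\le1}|p|^2|\hat\chi(p)|^2dp
 \lesssim\sum_{i=1}^d\norm{\chi(\cdot+e_i)-\chi}^2. \]
Each summand equals $\norm{\chi(\cdot+e_i)-\chi}_{L^1}$, which is at most $2|\Om|$ and at most
$|\p\Om|$.
\end{proof}

\section{Thick and visible cubes}\label{sec:cubes}

\sub{Parameters.} From now on
\[ K=\lceil k^\eps\rceil,\qquad \tau=k^{-70},\qquad s=400\log k. \]
Divide $\R^d$ into closed unit cubes. For such a cube $Q$ and a measurable $F\subset Q$,
the H\"older and Sobolev inequalities give
\begin{equation}\label{eq:sob}
 \norm u_{L^2(F)}\le C|F|^{1/(2d)}\norm u_{H^1(Q)}.
\end{equation}
Hence there is $\theta=\theta(d)>0$ such that $\norm{\nabla u}^2\ge4\norm u^2$ on $Q$ whenever
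$u\in H^1(Q)$ vanishes outside a set of measure less than $\theta$.
We call $Q$ \textit{thick} if $|\Om\cap Q|\ge\theta$, and \textit{visible} if
$|\Om\cap Q|\ge\tau$. Thick cubes are visible.

\begin{prop}\label{prop:thick}
There are at least $k$ thick cubes, and $|\Om|\lesssim k$.
\end{prop}

\begin{proof}
Suppose that $u\in H^1_0(\Om)$ has mean zero on every thick cube. The Poincar\'e inequality
and the choice of $\theta$ give $\norm{\nabla u}^2\ge4\norm u^2$. No non-zero combination of
the first $k$ Dirichlet eigenfunctions satisfies this, which proves the first claim.
Kr\"oger's inequality \cite{Kr} states that $\mu_{j+1}\le C(j/|\Om|)^{2/d}$.
Taking $j=k+g\le2k$ gives the second claim.
\end{proof}

\sub{Thin balls.}
A \textit{thin ball} is an open ball of radius $s$ which is concentric with a visible cube
and meets no thick cube.

\begin{prop}\label{prop:thin}
Any family of disjoint thin balls has at most $m$ members.
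\end{prop}

\begin{proof}
Let $B$ be a thin ball, centered at the origin for simplicity, and let $U=\Om\cap B$.
On $H^1_0(U)$ we have $\norm{\nabla v}^2\ge4\norm v^2$, so $q_U$ is coercive there.
Put $w_0=e^{-|x|/2}$, and let $v$ minimize $q_U(w_0+v)$ over $H^1_0(U)$.
Then $W=w_0+v$ solves $PW=0$ in $U$. Since the central cube is visible,
\[ q_U(W)\le q_U(w_0)=-\tfrac34\int_Uw_0^2\le-\tau/C. \]
We apply Agmon's argument \cite{Ag} with the weight $\rho=e^{|x|/4}$:
\[ \norm{\rho v}_{H^1}^2\lesssim\norm{\nabla(\rho v)}^2-\tfrac{17}{16}\norm{\rho v}^2
 =\re q_U(v,\rho^2v)=-\re q_U(w_0,\rho^2v)\lesssim\norm{\rho v}_{H^1}. \]
Thus $\norm{\rho W}_{H^1(U)}\lesssim1$. Multiply $W$ by a cutoff with bounded gradient,
supported in $B$ and equal to $1$ for $|x|\le s-1$. Since $e^{-s/4}=k^{-100}$, the resulting
function $w\in H^1(\Om)$ satisfies
\[ \norm w_{H^1}\lesssim1,\qquad q(w)\le-\tau/C,\qquad
 |q(w,\varphi)|\lesssim k^{-100}\norm\varphi_{H^1(U)}\quad(\varphi\in H^1_0(\Om)). \]
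For disjoint balls these functions have disjoint supports. Proposition \ref{prop:corr}
applies to their linear combinations, with the Euclidean norm on the coefficients.
\end{proof}

\sub{The envelope.}
Let $E$ be the open $K^5$-neighborhood of the union of the visible cubes.

\begin{prop}\label{prop:E}
The number of visible cubes, the volume of $E$, and the diameter of each component of $E$
are at most $k^2$. Moreover, $|E|\ge k$.
\end{prop}

\begin{proof}
Choose a maximal disjoint family of balls of radius $s$ concentric with visible cubes.
At most $m\le k$ of them are thin. The number of the others is $O(k)$, because there are
at most $|\Om|/\theta$ thick cubes. So there are $O(ks^d)$ visible cubes. This gives the
upper bounds if $\eps$ is small. The lower bound follows from Proposition \ref{prop:thick}.
\end{proof}

For $y\in\p E$ the open ball $B(y,K^5)$ meets no visible cube, and its boundary touches one.
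Choose such a cube. If $y$ is considered as a boundary point of a given component of $E$,
choose the cube in that component. We call $y$ \textit{thin} if the ball of radius $s$
concentric with the chosen cube is thin, and \textit{sharp} otherwise.
For a sharp $y$ we choose a thick cube $Q_y$ meeting this ball, with center $x_y$. Then
\begin{equation}\label{eq:xy} K^5\le|y-x_y|\le K^5+2s. \end{equation}

\section{Trees}\label{sec:trees}

\sub{Definitions.}
Put $r_j=K^{10+j}$, and let $h$ be the least integer with $r_h\ge k^{10}$. Then $h\le10/\eps$.

A \textit{tree of height $0$} is a single point. A \textit{tree of height $j\ge1$} is a finite
subset of a cube of side $r_j$, partitioned into trees of height $j-1$ called its
\textit{branches}. We require that, for some coordinate hyperplane, the projections of
distinct branches onto it lie at distance at least $r_{j-1}$ from each other.
A \textit{forest} is a finite union of trees of height at most $h$ whose mutual distances are
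at least $k^{10}$.

A subset of a forest is again a forest. Distinct points of a forest are at least $K^{10}$
apart. Hence a forest in $\p E$ has at most $k^2$ points, by Proposition \ref{prop:E},
and at most $m$ thin points, by Proposition \ref{prop:thin}.

\sub{Existence of large forests.}

\begin{prop}\label{prop:forest}
There is a forest $Y\subset\p E$ with $\#Y\gtrsim K^{-C}k^{1-1/d}$.
\end{prop}

\begin{proof}
Put $\beta=1-1/d$. We prove the following claim by induction on $j\le h$.
\textit{If a cube $Q$ of side $r_j$ satisfies $0<|E\cap Q|\le2^{-j-1}|Q|$, then $Q\cap\p E$
contains a tree of height $j$ with $\gtrsim(|E\cap Q|/r_0^d)^\beta$ points.}
For $j=0$ any point of $Q\cap\p E$ will do.

Let $j\ge1$. Divide $Q$ into $K^d$ subcubes, and let $f$ be the density of $E$ as a function
of the subcube. Put $t=2^{-j}$ and $f'=\min(f,t)$. The discrete Loomis--Whitney--Gagliardo
inequality \cite{LoW} implies that, for every finitely supported $\phi\ge0$ on $\Z^d$, there
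is a coordinate axis such that the maxima of $\phi$ over the columns parallel to it have sum
at least $(\sum\phi^{1/\beta})^\beta$. Applying this to $\phi=(f')^\beta$, we get
\begin{equation}\label{eq:LW}
 \sum_{\text{columns}}(\max f')^\beta\ge\Bigl(\sum f'\Bigr)^\beta.
\end{equation}
The number $N$ of subcubes with $f>t$ is at most $K^d/2$. The columns consisting entirely of
such subcubes contribute to \eqref{eq:LW} at most
\[ t^\beta N/K\le2^{-1/d}(tN)^\beta\le2^{-1/d}\Bigl(\sum f'\Bigr)^\beta. \]
Discard them, as well as the columns on which $f$ vanishes. In each remaining column we can
slide a subcube along the column to a position where the density of $E$ equals $\max f'$.
This density is at most $2^{-j}$, so the induction hypothesis applies there.
Keep the columns in the residue class modulo $2$ with the largest contribution.
The trees obtained in them are the branches of a tree of height $j$.
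It has the required size because $\sum f'\ge t\sum f$. This proves the claim.

Now divide $\R^d$ into cubes of side $r_h$, and keep a residue class modulo $2$ carrying at
least $2^{-d}$ of the volume of $E$. Since $|E|\le k^2$, the claim applies to each of these
cubes that meets $E$. The inequalities $\sum v_i^\beta\ge(\sum v_i)^\beta$ and $|E|\ge k$
complete the proof.
\end{proof}

In the plane we need a version adapted to the diameter.

\begin{prop}\label{prop:curve}
Let $d=2$, and let $E'$ be a component of $E$ of diameter $D$. Then $\p E'$ contains a tree
of height at most $h$ with $\gtrsim K^{-11}D$ points.
\end{prop}

\begin{proof}
We use two standard facts about planar continua. The boundary of the unbounded component of
$\R^2\setminus\overline{E'}$ is a continuum of diameter $D$, contained in $\p E'$.
If a continuum contains $x$ and a point at distance at least $\rho$ from $x$, then it contains
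a subcontinuum of diameter at least $\rho$ lying in $\overline{B(x,\rho)}$.

Consider a continuum of diameter at least $r_j/2$ in a disc of radius $r_j/2$.
We claim that it contains a tree of height $j$ with at least $(K/8)^j$ points.
This is clear for $j=0$. For $j\ge1$, one of its coordinate projections is an interval of
length at least $r_j/4$. Choose at least $K/8$ points of the continuum whose projections are
$2r_{j-1}$ apart. Around each of them apply the second fact with $\rho=r_{j-1}/2$, and then
the induction hypothesis. This proves the claim.

It remains to take the largest $j$ with $r_j\le D$, or a single point if $D<r_0$.
\end{proof}

\sub{Good directions.}
For $\omega\in S$ and $v\ne0$, let $\angle(\omega,v)$ be the sine of the angle between them.
Two distinct branches of a tree are \textit{aligned along $\omega$} if they contain points
$y$, $y'$ with $\angle(\omega,y-y')\le20/K$. A direction $\omega$ is \textit{good} for a point
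$y$ of a forest if, at every height, the branch containing $y$ is aligned along $\omega$ with
at most $K^\eps$ other branches of the same tree.
The following argument is a discrete form of Marstrand's projection theorem \cite{Ma}.

\begin{prop}\label{prop:good}
Let $Y$ be a forest.
\begin{enumerate}
\item For each $y\in Y$, the set of directions that are not good for $y$ has measure
$\lesssim K^{-\eps}\log K$.
\item Suppose that two good directions $\xi_y$, $\eta_y$ are chosen for each $y\in Y$.
Then there are $\xi_*,\eta_*\in S$ and $Y'\subset Y$ with $\#Y'\gtrsim K^{-C}\#Y$ such that
$|\xi_y-\xi_*|\le1/K$ and $|\eta_y-\eta_*|\le1/K$ for $y\in Y'$, and
\[ \angle(\xi_*,y-y')>10/K,\qquad\angle(\eta_*,y-y')>10/K \]
for all distinct $y,y'\in Y'$ in the same tree of the forest.
\end{enumerate}
\end{prop}

\begin{proof}
1. Fix a branch of a tree of height $j$. Consider another branch whose projection is at
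distance $tr_{j-1}$ from that of the first, so that $1\le t\lesssim K$. The directions of the
segments joining them lie within $O(1/t)$ of a single direction. So they are aligned along a
set of directions of measure $O(t^{1-d})$. There are $O(T^{d-1})$ branches with $t\le T$.
Hence the mean over $\omega$ of the number of aligned branches is $O(\log K)$.
Apply Chebyshev's inequality and sum over the heights.

2. By the pigeonhole principle, we can keep a fraction $\gtrsim K^{2-2d}$ of the points so that
$\xi_y$, $\eta_y$ lie within $1/K$ of fixed $\xi_*$, $\eta_*$. Join two branches of a tree by
an edge if they contain kept points violating one of the required inequalities.
Since the chosen directions are good, this graph has degree at most $2K^\eps$.
It can therefore be properly colored with at most $3K^\eps$ colors.
Working from height $1$ upwards, keep in each tree the color class with the most surviving
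points. The total loss is a factor of at most $(3K^\eps)^h\lesssim K^{10}$.
\end{proof}

\section{The trace norm}\label{sec:trace}

In this section $Y$ is a forest consisting of sharp points of $\p E$, and $U\subset\Om$ is an
open set containing $\Om\cap Q_y$ for all $y\in Y$. Let $\chi$ be its indicator function.
Fix a Schwartz function $\zeta\ge0$ with $\zeta(0)>0$ and with $\hat\zeta$ supported in the
unit ball. Put
\[ \chi_y(z)=\chi(x_y+z)\,\zeta(z/K^2). \]

\sub{Reflection at a sharp point.}

\begin{prop}\label{prop:signal}
For every $y\in Y$ there are good directions $\xi_y$, $\eta_y$ such that
$p_y=\eta_y-\xi_y$ satisfies
\[ 1/(30s)\le|p_y|\le10/(3s),\qquad|\hat\chi_y(p_y)|\ge\tfrac12K^{-8d}. \]
\end{prop}

\begin{proof}
Put $e=(y-x_y)/|y-x_y|$ and $\sigma=3s$. By \eqref{eq:xy}, the conditions $|z|\le K^{5/2}$ and
$z\cdot e>\sigma$ imply $x_y+z\in B(y,K^5)$. This ball meets no visible cube.
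Together with the decay of $\zeta$, this shows that the integral of $\chi_y$ over
$\{z\cdot e>\sigma\}$ is $o(K^{-8d})$ as $k\to\infty$. It is therefore enough to bound from below
\[ H(t)=\int_{z\cdot e\le\sigma}\chi_y(z)\,e^{-it(z\cdot e-\sigma)}\,dz. \]
This function is holomorphic in the upper half-plane and continuous up to the real axis.
It satisfies $|H|\le CK^{2d}$ there. The thick cube $Q_y$ gives $H(i/\sigma)\ge1/C$.

Let $\nu$ be the harmonic measure on $\R$ seen from $i/\sigma$, and let
$b=\nu\{|H|<K^{-8d}\}$. The Poisson--Jensen inequality gives
\[ -C\le\int\log|H|\,d\nu\le\bigl(-8db+2d(1-b)\bigr)\log K+C. \]
Thus $b\le1/4$ for large $k$. The set $\{1/10\le\sigma|t|\le10\}$ has $\nu$-measure greater than
$3/4$, and the density of $\nu$ is at most $\sigma$. So this set has a subset $T$ of Lebesgue
measure $\gtrsim1/s$ on which $|H|\ge K^{-8d}$.

For $\xi\in S$ let $\eta=\xi-2(\xi\cdot e)e$ be its mirror image. Then $\eta-\xi=te$ with
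$t=-2\xi\cdot e$. The directions $\xi$ with $t\in T$ have measure $\gtrsim1/s$.
Reflection preserves measure, and $K^{-\eps}\log K=o(1/s)$.
By Proposition \ref{prop:good}(1), we can choose such a $\xi$ so that both $\xi$ and $\eta$
are good.
\end{proof}

\sub{Almost orthogonality.}

\begin{prop}\label{prop:trace}
There is a cap $\Sigma$ such that $\norm{A^U_\Sigma}_1\gtrsim K^{-C}\#Y$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:good}(2) to the directions of Proposition \ref{prop:signal}.
Let $\Sigma$ be the cap centered at $\xi_*$. For each $y\in Y'$ we construct an operator $B_y$
on $L^2(\Sigma)$ whose pairing with $A$ is $\hat\chi_y(p_y)$.

Let $(p_y,n_y)$ be the coordinates of $(\xi_y,\eta_y)$ as in \eqref{eq:jac}. Fix a smooth
$a\ge0$ supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Put
\[ a_y(n)=a(K^2|n-n_y|^2),\qquad \bar a_y(p)=\int_{S\cap p^\perp}a_y(n)\,dn, \]
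\[ b_y(\xi,\eta)=-\frac{2K^{2d}}{(2\pi)^d}\,
 \frac{\hat\zeta(K^2(p_y-p))\,a_y(n)}{|p|^2J(p)\,\bar a_y(p)}. \]
On the support of the numerator, $|p|\gtrsim1/s$ and the direction of $p$ differs from that
of $p_y$ by $O(sK^{-2})$. Hence $\bar a_y\gtrsim K^{2-d}$ there. The support of $b_y$ lies within
$3/K$ of $\xi_*$ in the first variable and within $3/K$ of $\eta_*$ in the second.
In particular, it lies in $\Sigma\times\Sigma$. Each differentiation costs at most a factor
$K^2$, so the derivatives of $b_y$ of order $l$ are $O_l(K^{C+2l})$.

Let $B_y$ have the kernel $b_y(\xi,\eta)e^{ix_y\cdot(\eta-\xi)}$. By \eqref{eq:jac},
\[ \Tr(A_\Sigma B_y)=\frac{K^{2d}}{(2\pi)^d}\int\hat\chi(p)\,e^{ix_y\cdot p}\,
 \hat\zeta(K^2(p_y-p))\,dp=\hat\chi_y(p_y). \]

We claim that, for distinct $y,y'\in Y'$,
\begin{equation}\label{eq:CS}
 \norm{B_y^*B_{y'}}+\norm{B_yB_{y'}^*}\lesssim K^Ck^{-5}.
\end{equation}
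Put $v=x_y-x_{y'}$. The kernels of these products are integrals over $\omega\in S$ with phase
$\pm v\cdot\omega$. Their amplitudes are products of two functions of the type $b_y$,
supported within $3/K$ of $\xi_*$ or of $\eta_*$.

If $y$ and $y'$ lie in different trees, then $|v|\ge k^{10}/2$. Stationary phase on the sphere
gives the bound $K^C|v|^{-(d-1)/2}$, which suffices. If they lie in the same tree, then
$|v|\ge K^{10}/2$. By \eqref{eq:xy} and Proposition \ref{prop:good}(2), the gradient of the
phase has length at least $|v|/K$ on the support of the amplitude. Each integration by parts
then gains a factor $O(K^3/|v|)=O(K^{-7})$. After $\lceil1/\eps\rceil$ integrations we obtain
\eqref{eq:CS}.

We also have $\norm{B_y}\lesssim K^C$ and $\#Y'\le k^2$. The Cotlar--Stein lemma \cite{St}
states that the norm of $\sum B_y$ is at most the supremum over $y$ of
$\sum_{y'}\max(\norm{B_y^*B_{y'}},\norm{B_yB_{y'}^*})^{1/2}$. It gives
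$\norm{\sum c_yB_y}\lesssim K^C$ whenever $|c_y|=1$. Choosing the phases $c_y$ suitably, we get
\[ K^C\norm{A_\Sigma}_1\gtrsim\sum_{y\in Y'}|\hat\chi_y(p_y)|\ge\tfrac12K^{-8d}\,\#Y'. \qedhere \]
\end{proof}

\section{The isoperimetric bound}

\begin{thm}\label{thm:iso}
For $0<\alpha<1-1/d$ there is $c=c(d,\alpha)>0$ such that
$\mu_{k+\lfloor ck^\alpha/I(\Om)\rfloor}\le\lambda_k$ for every domain $\Om$ and every $k\ge1$.
\end{thm}

\begin{proof}
Take the forest of Proposition \ref{prop:forest}. If at least half of its points are thin,
then $m\gtrsim K^{-C}k^{1-1/d}$. Otherwise apply Proposition \ref{prop:trace} to its sharp
points, with $U=\Om$, and then Proposition \ref{prop:HS}. In both cases
\begin{equation}\label{eq:both}
 m\gtrsim K^{-C}\min\Bigl(k^{1-1/d},\ \frac{k^{2-2/d}}{\min(|\Om|,|\p\Om|)}\Bigr).
\end{equation}
By Proposition \ref{prop:thick}, $|\p\Om|\lesssim I(\Om)k^{1-1/d}$. Hence
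$g\ge m\gtrsim k^{1-1/d-C\eps}/I(\Om)$. Since $C$ does not depend on $\eps$, a small $\eps$
gives the theorem.
\end{proof}

\section{Splitting of negative directions}\label{sec:split}

In this section $d=2$, and $U$ is an arbitrary open subset of a disc of radius $D$, where
$2\le D\le k^2$. We place the center of the disc at the origin and put $F=\R^2\setminus U$.

\sub{An invertible problem.}
We add to the Helmholtz form on $\R^2$ an imaginary multiple of a positive form supported on
$F$. This does not change the equation in $U$. The estimate for the inverse must not depend
on the regularity of $F$.

\begin{prop}\label{prop:damp}
For every $r\in L^2(\R^2)$ there is a unique $z\in H^1(\R^2)$ such that
\begin{equation}\label{eq:damp}
 q_{\R^2}(z,\varphi)-i\bra{z,\varphi}_{H^1(F)}=\bra{r,\varphi}\qquad(\varphi\in H^1(\R^2)),
\end{equation}
where $\bra{z,\varphi}_{H^1(F)}=\int_F(\nabla z\cdot\nabla\bar\varphi+z\bar\varphi)$. It satisfies
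\[ \norm z_{H^1}\lesssim D^{3/2}\norm r,\qquad\norm z_{H^1(F)}\lesssim D^{3/4}\norm r. \]
\end{prop}

\begin{proof}
Add the compact form $2\int_Uz\bar\varphi$ to the left side of \eqref{eq:damp}.
The coefficients become $1$, $1-i$, and $-1-i$, which lie in a sector of angle less than $\pi$.
So the problem is Fredholm of index zero, and it suffices to prove the estimates.

Put $R=\norm r$ and $X=\norm z$. Taking $\varphi=z$ gives
\begin{equation}\label{eq:energy}
 \norm z_{H^1(F)}^2\le RX,\qquad\norm{\nabla z}^2\le X^2+RX.
\end{equation}
It remains to show that $X\lesssim D^{3/2}R$. We may assume that $X\ge R$ and $X>0$.

We have $Pz=r+f$, where $\bra{f,\varphi}=i\bra{z,\varphi}_{H^1(F)}$. Let $\Psi$ be a Fourier
multiplier with a real smooth compactly supported symbol, equal to $1$ on $\{|\xi|\le2\}$.
Put $z_0=\Psi z$ and $z_1=\Psi^2z$. Since $\norm{Pz}_{H^{-1}}\lesssim(RX)^{1/2}$, we get
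\begin{equation}\label{eq:low}
 \norm{z-z_j}_{H^1}^2+\norm{z_j}_{H^1(F)}^2\lesssim RX,\qquad j=0,1.
\end{equation}
Apply Lemma \ref{lem:sub} to the real and imaginary parts of the first derivatives of $z_1$,
with $\kappa=(R/X)^{1/3}$. This gives
\begin{equation}\label{eq:second}
 \norm{\nabla^2z_1}_{L^2(F)}^2\lesssim R^{1/3}X^{5/3}.
\end{equation}

We now use a multiplier of Rellich--Morawetz type \cite{Mo}. Let $b$ be a smooth compactly
supported vector field with $b(x)=x$ for $|x|\le D$, $|b|\lesssim D$, and $|\nabla b|\lesssim1$.
Integration by parts gives
\[ \re\bra{Pz_0,b\cdot\nabla z_0}=\int\Bigl(\re\sum_{j,l}\p_jb_l\,\p_jz_0\,\p_l\bar z_0
 +\tfrac12\dv b\,(|z_0|^2-|\nabla z_0|^2)\Bigr). \]
In the disc the integrand equals $|z_0|^2$. The complement of the disc lies in $F$, so by
\eqref{eq:low} it contributes $O(RX)$. Therefore
\[ X^2\lesssim RX+|\bra{r+f,v}|,\qquad
 v=\Psi(b\cdot\nabla z_0)=b\cdot\nabla z_1+[\Psi,b]\cdot\nabla z_0. \]
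Clearly $\norm v\lesssim DX$. The commutator is bounded from $L^2$ to $H^1$, because $\Psi$ has
a Schwartz kernel and $b$ is Lipschitz. So \eqref{eq:low} and \eqref{eq:second} give
$\norm v_{H^1(F)}\lesssim X+DR^{1/6}X^{5/6}$. Using \eqref{eq:energy} and $R\le X$, we obtain
\[ X^2\lesssim R^{1/2}X^{3/2}+DR^{2/3}X^{4/3}. \]
This implies $X\lesssim D^{3/2}R$.
\end{proof}

\sub{Correction of approximate solutions.}
For $1\le\ell\le D$, equip $H^2(\R^2)$ with the Hilbert norm
\[ \norm w_\ell^2=\ell^{-1}\norm w^2+\ell\norm{Pw}^2. \]
Then $\norm w_{H^1}^2\lesssim\ell\norm w_\ell^2$. The form $q_U$ is compact for this norm.
We call the eigenvalues of the associated operator the \textit{$\ell$-eigenvalues}.

Put $\delta=k^{-14}$. Let $m_U$ be the maximal dimension of a space of functions
$u\in H^1(\R^2)$ such that
\begin{equation}\label{eq:margin}
 Pu=0\ \text{ in }U,\qquad q_U(u)\le-\delta\norm u_{H^1(\R^2)}^2.
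\end{equation}
It is finite by Rellich's theorem and the Lipschitz regularity of $\Om$ in our application,
where it will be bounded by $m$. In general the statements below are trivial if it is infinite.

\begin{prop}\label{prop:few}
There is $\Lambda\lesssim D^{3/4}$ such that, for $D^{3/4}\le\ell\le D$, at most $m_U$ of the
$\ell$-eigenvalues lie below $-\Lambda$.
\end{prop}

\begin{proof}
Given $w$, solve \eqref{eq:damp} with $r=Pw$ and put $u=w-z$. Then $Pu=0$ in $U$.
Write $q_U=q_{\R^2}-q_F$, and use \eqref{eq:damp} with $\varphi=w$ and $\varphi=z$. This gives
\[ |q_U(z,w)|\lesssim D^{3/4}\norm r\,\norm w_{H^1},\qquad|q_U(z)|\lesssim D^{3/2}\norm r^2. \]
Since $\norm r^2\le\ell^{-1}\norm w_\ell^2$ and $\ell\ge D^{3/4}$, we obtain
\[ |q_U(u)-q_U(w)|\le CD^{3/4}\norm w_\ell^2,\qquad\norm u_{H^1}^2\lesssim D^3\norm w_\ell^2. \]
Take $\Lambda=2CD^{3/4}$. On the spectral subspace below $-\Lambda$, the linear map
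$w\mapsto u$ is injective and its image satisfies \eqref{eq:margin}.
\end{proof}

\sub{Splitting.}

\begin{prop}\label{prop:split}
For every cap, $\norm{A^U_\Sigma}_1\lesssim KD^{3/4}m_U+k^{-1}$.
\end{prop}

\begin{proof}
For $D^{3/4}\le\ell\le D$, let $t(\ell)$ be the sum of the moduli of the $m_U$ lowest negative
$\ell$-eigenvalues, or of all of them if there are fewer. Let $(v_\gamma)$ be a finite family
with $\norm{\sum c_\gamma v_\gamma}_\ell^2\le\beta\sum|c_\gamma|^2$ for all coefficients.
The spectral theorem and Proposition \ref{prop:few} give
\begin{equation}\label{eq:bessel}
 -\sum_\gamma q_U(v_\gamma)\le\beta\,t(\ell)+\Lambda\sum_\gamma\norm{v_\gamma}_\ell^2.
\end{equation}

1. Put $N=\lceil1/\eps\rceil$ and $L=D^{1/(4N)}$, so that $L\le K$. We claim that
\begin{equation}\label{eq:step}
 t(\ell)\lesssim t(\ell')+L\Lambda m_U\qquad\text{for }\ell'=\ell/L\ge D^{3/4}.
\end{equation}
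Let $(w_i)$ be orthonormal eigenvectors realizing $t(\ell)$. Choose a smooth partition
$\sum_a\phi_a^2=1$ subordinate to squares $Q_a$ of side $2\ell'$ with bounded overlap, with
$|\nabla^j\phi_a|\lesssim(\ell')^{-j}$ for $j=1,2$. For every $w$,
\[ \norm{\phi_aw}_{\ell'}^2\lesssim(\ell')^{-1}\norm w_{H^1(Q_a)}^2+\ell'\norm{Pw}_{L^2(Q_a)}^2. \]
Summation over $a$ gives $\sum_a\norm{\phi_aw}_{\ell'}^2\lesssim L\norm w_\ell^2$.
By Lemma \ref{lem:loc}, each single term is $\lesssim\norm w_\ell^2$.
By bounded overlap, the family $(\phi_aw_i)$, with $Q_a$ meeting $U$, therefore satisfies the
hypothesis of \eqref{eq:bessel} at the scale $\ell'$ with $\beta\lesssim1$. Finally,
\[ \sum_aq_U(\phi_aw_i)=q_U(w_i)+\int_U\sum_a|\nabla\phi_a|^2|w_i|^2\le q_U(w_i)+CL. \]
Now \eqref{eq:bessel} gives \eqref{eq:step}.

2. All $\ell$-eigenvalues are $O(\ell)$, so $t(D^{3/4})\lesssim D^{3/4}m_U$.
Applying \eqref{eq:step} $N$ times, we get $t(D)\lesssim KD^{3/4}m_U$.

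3. Let $\phi$ be a cutoff at the scale $D$, equal to $1$ on the disc. By Lemma \ref{lem:loc},
\[ \norm{\phi u_f}_D^2\lesssim\norm f^2,\qquad\norm{\phi u_f}_{H^1}^2\le CD\norm f^2. \]
The second estimate shows that $A_\Sigma$ has at most $m_U$ eigenvalues below $-CD\delta$.
By the first estimate and \eqref{eq:bessel}, the sum of their moduli is
$\lesssim t(D)+\Lambda m_U$.

The operator $A$ maps $L^2(S)$ to $H^3(S)$ with norm $O(D^5)$. So the singular values of
$A_\Sigma$ satisfy $s_j\lesssim D^5j^{-3}$. The remaining negative eigenvalues therefore
contribute at most
\[ \sum_j\min(CD\delta,s_j)\lesssim(D\delta)^{1/2}\sum_js_j^{1/2}\lesssim\delta^{1/2}D^3\le k^{-1}. \]
Identity \eqref{eq:tr0} completes the proof.
\end{proof}

\section{The universal bound}

\begin{thm}\label{thm:main}
Let $0<\alpha<1/8$ if $d=2$, and $0<\alpha<1-2/d$ if $d\ge3$. There is $c=c(d,\alpha)>0$ such
that $\mu_{k+\lfloor ck^\alpha\rfloor}\le\lambda_k$ for every domain in $\R^d$ and every $k\ge1$.
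\end{thm}

\begin{proof}
For $d\ge3$, inequality \eqref{eq:both} and the bound $|\Om|\lesssim k$ give
$g\gtrsim k^{1-2/d-C\eps}$, as required.

Let $d=2$. Denote the components of $E$ by $E_j$ and their diameters by $D_j$, and put
$U_j=\Om\cap E_j$.

1. We first show that
\begin{equation}\label{eq:glue} m\ge\sum_jm_{U_j}. \end{equation}
Choose smooth cutoffs $0\le\phi_j\le1$ with bounded gradients, supported in $E_j$ and equal to
$1$ near the visible cubes contained in $E_j$. Let $u_j$ range over finite-dimensional spaces
satisfying \eqref{eq:margin} for $U_j$. Put
\[ w=\sum_j\phi_ju_j,\qquad|a|^2=\sum_j\norm{u_j}_{H^1(\R^2)}^2. \]
Let $\Om_0$ be the part of $\Om$ outside the visible cubes. By \eqref{eq:sob},
$\norm v_{L^2(\Om_0)}\lesssim\tau^{1/4}\norm v_{H^1(\R^2)}$ for every $v$.
On $U_j\setminus\Om_0$ we have $\phi_j=1$, and everywhere $\phi_j^2|\nabla u_j|^2\le|\nabla u_j|^2$.
Hence
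\[ q(w)\le\sum_jq_{U_j}(u_j)+C\tau^{1/4}|a|^2\le-\tfrac12\delta|a|^2. \]
For $\varphi\in H^1_0(\Om)$ we have $\phi_j\varphi\in H^1_0(U_j)$, so
$q_{U_j}(u_j,\phi_j\varphi)=0$. Therefore
\[ |q(w,\varphi)|=\Bigl|\sum_j\int_{\Om_0}\nabla\phi_j\cdot
 (u_j\nabla\bar\varphi-\bar\varphi\,\nabla u_j)\Bigr|\lesssim\tau^{1/4}|a|\,\norm\varphi_{H^1}. \]
Since $k\tau^{1/4}=o(\delta)$, Proposition \ref{prop:corr} gives \eqref{eq:glue}.

2. By Proposition \ref{prop:curve}, $\p E_j$ contains a tree with $\gtrsim K^{-11}D_j$ points.
Let $n_j$ be the number of its thin points. Thin balls arising from different components are
disjoint, so $\sum_jn_j\le m$ by Proposition \ref{prop:thin}.

If at least half of the points of the tree are thin, then $n_j\gtrsim K^{-11}D_j$.
Otherwise apply Proposition \ref{prop:trace} to its sharp points, with $U=U_j$.
Together with Proposition \ref{prop:split}, this gives
\[ K^{-C}D_j\lesssim KD_j^{3/4}m_{U_j}+k^{-1}. \]
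The last term can be absorbed if $\eps$ is small. In both cases
$n_j+m_{U_j}\gtrsim K^{-C}D_j^{1/4}$.

3. The component $E_j$ contains at most $D_j^2$ thick cubes. So $\sum_jD_j^2\ge k$ by
Proposition \ref{prop:thick}. We conclude that
\[ 2g\ge2m\ge\sum_j(n_j+m_{U_j})\gtrsim K^{-C}\Bigl(\sum_jD_j^2\Bigr)^{1/8}\gtrsim k^{1/8-C\eps}. \]
A small $\eps$ gives the theorem.
\end{proof}

\appendix

\section{Two estimates in the plane}

This appendix contains the two elementary estimates used in Section \ref{sec:split}.

\begin{lem}\label{lem:sub}
For every measurable $F\subset\R^2$, every real $v\in H^4(\R^2)$, and every $\kappa>0$,
\[ \int_F|\nabla v|^2\lesssim\kappa\norm v_{H^4}^2+\kappa^{-2}\int_Fv^2. \]
\end{lem}

\begin{proof}
Let $Q$ be a unit square and $M=\norm v_{C^2(Q)}$. Let $T$ be the truncation of $v$ at the
levels $\pm\kappa M$. On each unit segment in $Q$ parallel to an axis, integration by parts gives
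\[ \int_{\{|v|<\kappa M\}}(v')^2=\int T'v'\le3\kappa M^2. \]
At the other points of $Q$ we have $|\nabla v|^2\le2M^2\le2\kappa^{-2}v^2$. Hence
\[ \int_{F\cap Q}|\nabla v|^2\le6\kappa M^2+2\kappa^{-2}\int_{F\cap Q}v^2. \]
Sum over the unit squares, using the Sobolev inequality $M\lesssim\norm v_{H^4(Q)}$.
\end{proof}

The second estimate is a form of the Agmon--H\"ormander bound \cite{AH}.

\begin{lem}\label{lem:loc}
Let $Q$ be a square of side $\rho\ge1$, and let $\ell\ge1$. For $w\in H^2(\R^2)$ and
$f\in L^2(S)$,
\[ \norm w_{H^1(Q)}^2\lesssim\rho\norm w_\ell^2,\qquad\norm{u_f}_{H^1(Q)}^2\lesssim\rho\norm f^2. \]
\end{lem}

\begin{proof}
Use a finite smooth partition of unity in frequency. The piece of $w$ away from the unit circle
has $H^1$-norm $\lesssim\norm{Pw}\le\norm w_\ell$. After a rotation, each other piece has
frequencies in a bounded subset of $\{\xi_1\ge1/2,\ |\xi_2|\le1/2\}$.
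Let $v$ be such a piece or one of its first derivatives. Then
\[ \norm{(-i\p_1-(1+\p_2^2)^{1/2})v}\lesssim\norm{Pw}, \]
and the square root is self-adjoint on these frequencies. It follows that
\[ \sup_{x_1}\norm{v(x_1,\cdot)}_{L^2(\R)}^2\lesssim\norm w\,\norm{Pw}\le\norm w_\ell^2. \]
Integration over an interval of length $2\rho$ gives the first estimate. For the corresponding
pieces of $u_f$, Plancherel's theorem in $x_2$ bounds the same supremum by $C\norm f^2$.
This gives the second estimate.
\end{proof}

\end{document}
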